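\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}

\title{Heawood's empire problem via absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Heawood's empire problem in all but finitely many cases. In 1890, Heawood bounded the number of colours needed for a map on a surface $S$ whose countries are grouped into empires of at most $m$ countries each. We prove that his bound is attained for all but finitely many pairs $(S,m)$. This was previously known when $m=1$, when $S$ has non-negative Euler characteristic, and for some residue classes of the bound.

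Our main result allows the size of each empire to be prescribed separately. It shows that if $n$ is large and the sizes are nearly equal, then Euler's formula is the only obstruction to the existence of $n$ pairwise adjacent empires. In particular, we determine the splitting number of every large complete graph on every surface. The proof adapts the absorption method which Glock, K\"uhn, Lo and Osthus developed for designs.
\end{abstract}

\maketitle

\section{Introduction}

Map colouring is one of the oldest subjects in graph theory. For most surfaces, an upper bound on the number of colours follows quickly from Euler's formula. The difficulty lies in constructing maps which attain it. Such maps must realise every pair of colours with almost no waste, and so they are close relatives of combinatorial designs.

\subsection{Background}
A \emph{surface} is a compact connected $2$-manifold without boundary, orientable or not. We write $\chi(S)$ for the Euler characteristic of $S$ and call $2-\chi(S)$ its \emph{Euler genus}. A \emph{map} on $S$ is a finite family of closed discs with disjoint interiors, called \emph{countries}, which is partitioned into \emph{empires}. Two empires are \emph{adjacent} if a country of one shares a boundary arc with a country of the other. Let $c(S,m)$ be the least number of colours with which the empires of any map on $S$ can be coloured, adjacent empires receiving different colours, if each empire has at most $m$ countries.

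In 1890, Heawood~\cite{Heawood} proved that
\begin{equation}\label{eq:heawood}
c(S,m)\le H(S,m):=\left\lfloor \frac{6m+1+\sqrt{(6m+1)^2-24\chi(S)}}{2}\right\rfloor ,
\end{equation}
unless $S$ is the sphere and $m=1$ (where \eqref{eq:heawood} is the four colour theorem). \emph{Heawood's empire problem} asks whether equality holds; see Jensen and Toft~\cite[Chapter~3]{JT} and Hutchinson~\cite{Hut}.

The case $m=1$ is the map colour theorem of Ringel and Youngs~\cite{RY,Ringel}. Here equality holds except for the Klein bottle, which Franklin~\cite{Franklin} showed to be an exception. For $m\ge2$, Heawood himself settled the case of the sphere with $m=2$. Jackson and Ringel proved equality for the sphere~\cite{JRplane} and the projective plane~\cite{JRproj}. The torus is due to Taylor, and the Klein bottle to Jackson and Ringel and to Borodin (see~\cite{JT,Hut}). For general surfaces, Jackson and Ringel~\cite{JR} proved equality when $H(S,m)$ lies in certain residue classes modulo~$12$. To our knowledge, the problem has otherwise remained open.

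\subsection{Empires on arbitrary surfaces}
Our first result needs no congruence condition and no relation between $m$ and the genus.

\begin{theorem}[Empire colour theorem]\label{thm:empire}
There is an $n_0\in\bN$ such that $c(S,m)=H(S,m)$ for every surface $S$ and every $m\in\bN$ with $H(S,m)\ge n_0$. In particular, equality holds in \eqref{eq:heawood} for all but finitely many pairs $(S,m)$.
\end{theorem}

Thus Heawood's bound is exact on all surfaces once $m$ is large, and for all $m$ once the genus is large. The Klein bottle shows that some exceptions must be allowed. The value of $n_0$ given by our proof is very large, and we do not decide the finitely many cases below it.

\subsection{Varying empire sizes}
We will deduce Theorem~\ref{thm:empire} from the following existence result.

\begin{theorem}[Pairwise adjacent empires]\label{thm:main}
There are $\eps>0$ and $n_0\in\bN$ such that the following holds for all $n\ge n_0$. Let $S$ be a surface, and let $m_1,\dots,m_n$ be positive integers, any two of which differ by at most $\eps n$. Then $S$ carries a map with $n$ pairwise adjacent empires, of which the $v$th has at most $m_v$ countries, if and only if
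\begin{equation}\label{eq:euler}
\binom n2\le 3\Big(\sum_{v=1}^n m_v-\chi(S)\Big).
\end{equation}
\end{theorem}

Some restriction on the sizes is needed. For instance, if $S$ is the sphere, $m_1=n^2$ and all other $m_v$ equal $1$, then \eqref{eq:euler} holds but there is no such map.

\subsection{Splitting numbers}
To \emph{split} a vertex of a graph is to replace it by two vertices and to share out its edges between them. The \emph{splitting number} of a graph on $S$ is the least number of splittings after which it embeds in $S$. For complete graphs, this was determined on the sphere by Hartsfield, Jackson and Ringel~\cite{HJR}, and on the torus and the projective plane by Hartsfield~\cite{Har1,Har2}.

\begin{cor}\label{cor:split}
For all sufficiently large $n$ and every surface $S$, the splitting number of $K_n$ on $S$ is $\max\{0,\lceil \frac13\binom n2\rceil-n+\chi(S)\}$.
\end{cor}

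\subsection{Outline of the paper}
We fix notation in Section~\ref{sec:notation}. Section~\ref{sec:outline} describes the method and its sources. Section~\ref{sec:tools} provides tools for labelling, joining and decomposing, and Section~\ref{sec:absorbers} constructs the absorber. We prove the results above in Section~\ref{sec:proof}, apart from a divisibility lemma whose proof is postponed to Section~\ref{sec:div}.

\section{Notation}\label{sec:notation}

\subsection{Basic terminology}
Throughout, $V:=\{1,\dots,n\}$ and $K_n$ is the complete graph on $V$. The elements of $V$ are called \emph{labels}. For a graph $G$, we write $|G|$ for its number of edges, $d_G(v)$ for the degree of $v$, and $\delta(G)$ and $\Delta(G)$ for its minimum and maximum degree. A statement made for $a\ll b$ holds whenever $a>0$ is small enough in terms of $b$. Longer hierarchies are chosen from right to left. The expression $b\pm c$ stands for a number in $[b-c,b+c]$.

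\subsection{Labelled triangulations}
A \emph{triangulation} $T$ is a loopless multigraph embedded in a disjoint union of surfaces so that every face is an open disc bounded by a cycle of length three. Parallel edges are allowed. By Euler's formula,
\begin{equation}\label{eq:count}
|T|=3(|V(T)|-\chi(T)),
\end{equation}
where $\chi(T)$ is the Euler characteristic of the underlying space. We call $T$ \emph{labelled} if every vertex has a label and adjacent vertices have different labels. An edge then \emph{covers} the pair of labels at its ends, and $n_T(v)$ denotes the number of vertices with label $v$.

We will use three operations.
\begin{enumerate}[label=(T\arabic*)]
\item To \emph{subdivide} a face, put a new vertex into it and join this to the three corners.
\item To add a \emph{tube} between vertex-disjoint faces $x_1x_2x_3$ and $y_1y_2y_3$, remove them and attach an annulus triangulated by the six new edges $x_iy_i$ and $x_iy_{i+1}$ (indices modulo $3$).
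\item Let $uxy$ and $u'ab$ be vertex-disjoint faces, where $u$ and $u'$ have the same label. To \emph{merge} $u$ with $u'$, remove these faces, identify $u'$ with $u$, and insert the faces $uxa$, $xya$, $yab$, $ybu$. The new edges are $xa$, $ya$, $yb$.
\end{enumerate}
A merge amounts to adding a tube which contains the edge $uu'$ and then contracting this edge. So (T2) and (T3) have the same topological effect, and each lowers $\chi$ by $2$. If all components are oriented, we always order $y_1,y_2,y_3$ and $a,b$ so that the orientations extend to the result. If some component is non-orientable, then so is the result.

A system of \emph{ports} for a set $W$ of vertices assigns to each $u\in W$ a face containing $u$, with different vertices receiving different faces. Hall's theorem gives the following.

\begin{fact}\label{fact:ports}
If every vertex of $W$ lies on at least three faces from a set $\cF$, then ports for $W$ can be chosen from $\cF$.
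\end{fact}

\section{Outline of the methods}\label{sec:outline}

By duality, it suffices to find a labelled triangulation of $S$ which covers every pair and uses each label $v$ exactly $m_v$ times. In the extremal case of \eqref{eq:euler}, every pair must be covered exactly once.

\subsection{Absorption}
We follow the strategy by which Glock, K\"uhn, Lo and Osthus~\cite{GKLO} constructed $F$-designs. An absorber, built from transformers, is set aside at the start. The rest of the host graph is then covered in such a way that the leftover is one which the absorber can handle. Three further devices from~\cite{GKLO} reappear here: greedy rooted embeddings, packing a given graph into a regular one before decomposing, and degree shifters.

We decompose most of $K_n$ into triangulated surfaces of bounded size. For this we use a theorem from~\cite{GKLMO} which is proved by iterative absorption, so we need no vortex of our own. The pieces are then joined into a single surface using edges from a sparse random reserve $R$. Finally the absorber covers whatever is left of $R$.

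An absorber which serves all leftovers of a reserve is a central feature of the work of Delcourt and Postle~\cite{DP}; see also Keevash~\cite{Keevash}. Splicing together the pieces of an $F$-decomposition was used for Euler tours in~\cite{GJKO}. Near-triangular embeddings were obtained by probabilistic packing arguments in~\cite{AG,RT}. Edwards~\cite{Edwards} characterised the graphs which arise from $K_n$ by splitting vertices within several classes, for example that of large triangle-free planar graphs of bounded degree.

\subsection{Controlling the surface and the empires}
If the empires are small, we use pieces of large genus and merge all their vertices into a fixed base. If the empires have linear size, we mix planar pieces with pieces of large genus, in a proportion which gives nearly the right genus. In both cases small errors in the genus and in the sizes remain. To correct them, the absorber contains optional tubes and optional vertices.

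\subsection{Transformers and selectors}
The main new ingredient is the absorber itself. Since $S$ may have small genus, the absorber cannot use up any handles. Moreover, absorbing a leftover must not change the size of any empire. We achieve both by an absorber which acts only by retriangulating polygons. A quadrilateral covers either of its two diagonals, and this gives our transformers. A larger polygon, combined with transformers, gives a `selector', which covers any one edge from a given list. The selectors are then arranged according to a template of Montgomery~\cite{Mont}.

\section{Tools}\label{sec:tools}

\subsection{Rooted labellings}
Let $J$ be a graph and let $G$ be a graph on $V$. A labelling of some of the vertices of $J$ is \emph{$G$-good} if labelled vertices at distance one or two in $J$ have different labels, and the edges with two labelled ends cover distinct edges of $G$. The \emph{load} of a label is the number of vertices which have it.

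\begin{lemma}\label{lem:label}
Let $1/n\ll\eta'\le\eta\ll\xi,1/D$. Suppose that $\Delta(J)\le D$ and that any $D$ or fewer vertices of $G$ have at least $\xi n$ common neighbours. Consider a $G$-good partial labelling of $J$ with loads at most $\eta n$, which leaves at most $\eta'n^2$ vertices unlabelled. Then it extends to a $G$-good labelling of $J$ in which each label is used on at most $3\eta'n/\xi$ further vertices.
\end{lemma}

\begin{proof}
We label the vertices one at a time. Call a label \emph{full} once it has been used on at least $2\eta'n/\xi$ further vertices. We never use a full label, so all loads stay below $4\eta n/\xi$. At most $\xi n/2$ labels are ever full.

Let $u$ be the next vertex. The labels of its labelled neighbours are distinct and have at least $\xi n$ common neighbours in $G$. From these we discard the full labels, the at most $D^2$ labels within distance two of $u$, and the at most $4D^2\eta n/\xi$ labels which would make an edge at $u$ cover a pair that is already covered. Some label remains, and we give it to $u$.
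\end{proof}

If $G$ is nearly complete, the labels can also be spread almost evenly.

\begin{lemma}\label{lem:balanced}
Let $1/n\ll\eta\le\beta\ll1/D$. Suppose that $\Delta(J)\le D$, $|V(J)|\le\eta n^2$ and $\delta(G)\ge(1-2\beta)n$. Consider a $G$-good partial labelling of $J$ with loads at most $\eta n$, and a partition of the unlabelled vertices into at most $D$ sets $W_i$. Then the labelling extends to a $G$-good labelling of $J$ in which, for all $i$, each label is used on $|W_i|/n\pm\sqrt\beta\eta n$ vertices of $W_i$.
\end{lemma}

\begin{proof}
As long as some $W_i$ has more than $\beta^{2/3}\eta n^2$ unlabelled vertices, we perform a round in which each label in turn is given to one more vertex of $W_i$. All loads stay at most $2\eta n$.

To see that a round can be completed, consider a label $a$. It can be given to an unlabelled vertex $u$ unless one of two things happens. The first is that $u$ is within distance two of a vertex labelled $a$, which holds for at most $2D^2\eta n$ vertices $u$. The second is that a neighbour of $u$ has a label $b$ such that $ab$ is already covered or is not in $G$. There are at most $(2D\eta+2\beta)n$ such labels $b$, and so at most $8D^2\beta\eta n^2$ such vertices $u$. Together these are fewer than $\beta^{2/3}\eta n^2-n$ vertices, as required.

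At the end, each label has been used between $|W_i|/n-\beta^{2/3}\eta n$ and $|W_i|/n$ times in $W_i$. At most $D\beta^{2/3}\eta n^2$ vertices are unlabelled. Lemma~\ref{lem:label} with $\xi=1/2$ labels them, using each label at most $6D\beta^{2/3}\eta n\le\sqrt\beta\eta n$ more times.
\end{proof}

\subsection{The base and the reserve}
We use the map colour theorem in the following form.

\begin{theorem}[Ringel and Youngs, see~\cite{Ringel}]\label{thm:RY}
For $s\ge8$, the graph $K_s$ embeds in a surface $S$ if and only if $\binom s2\le3(s-\chi(S))$. In particular, $K_s$ triangulates an orientable surface if $s\equiv0,7\pmod{12}$.
\end{theorem}

Let $1/n\ll\beta\le1/100$ with $1/\beta\in\bN$. Partition $V$ into $1/\beta$ \emph{groups} of size $\beta n\pm19$, each size being congruent to $0$ or $7$ modulo $12$. (Choose $0\le i\le11$ with $7i\equiv n\pmod{12}$, divide $n-7i$ as evenly as possible into multiples of $12$, and add $7$ to $i$ of them.) Let $G$ be the graph of all pairs which meet two groups, so $\delta(G)\ge(1-2\beta)n$. The \emph{base} $B$ is a union of orientable triangulations of the complete graphs on the groups, with each vertex labelled by itself. Thus $B$ covers each pair in $K_n-G$ exactly once.

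Let $\cF$ be a set of faces of $B$ and let $G'\subseteq G$. We call $(\cF,G')$ \emph{$\xi$-rich} if for all $v,x,y$ with $vx,vy\in G$, there are at least $\xi n$ faces $vab\in\cF$ with $xa,xb,ya,yb\in G'$. Each $a\neq v$ lies on at most two faces of $B$ at $v$. So deleting a graph of maximum degree $\gamma n$ from $G'$ leaves a $(\xi-4\gamma)$-rich pair.

\begin{lemma}\label{lem:reserve}
Let $1/n\ll p,\beta$, and let $G$ and $B$ be as above. There are a graph $R\subseteq G$ and a partition $\cF_1,\cF_2$ of the faces of $B$ such that
\begin{enumerate}[label={\rm(R\arabic*)}]
\item\label{R1} $d_R(v)=(1-\beta)pn\pm n^{2/3}$ for all $v\in V$;
\item\label{R2} any six or fewer vertices have at least $p^6n/2$ common neighbours in $R$;
\item\label{R3} $(\cF_1,G)$ is $\beta/3$-rich and $(\cF_2,R)$ is $\beta p^4/5$-rich.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each edge of $G$ into $R$ with probability $p$, and each face into $\cF_1$ or $\cF_2$ with probability $1/2$, all independently. For the second part of \ref{R3}, fix $v,x,y$ and take $\beta n/2-O(1)$ faces at $v$ which pairwise meet only in $v$. Each of them qualifies with probability at least $p^4/2$, independently. All three properties now follow from Chernoff's inequality and a union bound.
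\end{proof}

The next lemma removes surplus copies of labels. It applies to any labelled triangulation obtained from $B$ by adding components and merging vertices into $B$.

\begin{lemma}[Merging lemma]\label{lem:merge}
Let $1/n\ll\eta\ll\xi$. Let $T$ be such a triangulation, and suppose that $(\cF,G')$ is $\xi$-rich, where all members of $\cF$ are faces of $T$. Let $W$ be a set of vertices outside $B$ with a system of ports. Suppose that the edges of the ports cover pairs in $G$, and that each label occurs on at most $\eta n$ ports.

Then every vertex of $W$ can be merged with the vertex of $B$ having the same label, in such a way that only ports and members of $\cF$ are removed. The new edges cover distinct pairs in $G'$, and these form a graph of maximum degree at most $4\sqrt\eta n$.
\end{lemma}

\begin{proof}
We treat the at most $\eta n^2$ vertices of $W$ in turn. Suppose that $u\in W$ has label $v$ and that its port has labels $v,x,y$. We will merge using this port and a face $vab\in\cF$, and we call $a$ and $b$ the \emph{helpers} of the merge. A label is \emph{busy} if it has been a helper at least $\sqrt\eta n$ times. At most $2\sqrt\eta n$ labels are ever busy, and we never choose them as helpers. So each label takes part in at most $2\sqrt\eta n$ merges, and lies in at most $4\sqrt\eta n$ new pairs.

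There are at least $\xi n$ faces $vab\in\cF$ with $xa,xb,ya,yb\in G'$. At most $2\sqrt\eta n$ of them have been removed. At most $10\sqrt\eta n$ labels are busy or lie in a new pair with $x$ or $y$, and each of these rules out at most two faces. Since $22\sqrt\eta<\xi$, a suitable face remains.
\end{proof}

\subsection{Regular decompositions}
A graph $G'$ is \emph{$F$-divisible} if $|F|$ divides $|G'|$ and the greatest common divisor of the degrees of $F$ divides every degree of $G'$. The following is the main theorem of Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO}, combined with the results on fractional decompositions of Yuster~\cite{Yuster} and Dross~\cite{Dross}. (It holds with any constant above $0.9$.)

\begin{theorem}\label{thm:dec}
Let $F$ be a graph of chromatic number three and let $n$ be sufficiently large. Then every $F$-divisible graph on $n$ vertices with minimum degree at least $0.95n$ is an edge-disjoint union of copies of $F$.
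\end{theorem}

We will prove the next lemma in Section~\ref{sec:div}.

\begin{lemma}\label{lem:div}
Let $1/n\ll\xi,1/K$ with $K$ even. Let $G_0$ and $R$ be edge-disjoint graphs on $V$ such that any two vertices have at least $\xi n$ common neighbours in $R$. Then there is $R^*\subseteq R$ with $\Delta(R^*)\le\sqrt n$ such that all degrees of $G_0\cup R^*$ are divisible by $K$.
\end{lemma}

Let $h\ge4$ be even. We use two kinds of \emph{pieces}. Both are orientable and $3$-colourable, have $3h^2$ edges, and contain two vertex-disjoint faces.

The \emph{planar piece} is the sphere obtained by joining two vertices to a cycle of length $h^2$. The \emph{dense piece} is the classical triangulation by $K_{h,h,h}$. It has vertices $x_i,y_i,z_i$ for $i\in\bZ_h$, and its faces are the triples $x_iy_jz_k$ with $i+j+k\in\{0,1\}$. Every vertex link is a single cycle. Orienting the faces of sum $0$ one way and those of sum $1$ the other way shows that the surface is orientable. Its Euler genus is $(h-1)(h-2)$. Every vertex lies on exactly four faces with $j-i\in\{0,1\}$. So by Fact~\ref{fact:ports}, the dense piece has a system of ports in which each vertex lies on at most four ports.

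For $0\le b\le h$, let $H_b$ be the disjoint union of $b$ dense pieces and $h-b$ planar pieces. Thus $|H_b|=3h^3$ and $|V(H_b)|\le 2h^3$.

\begin{lemma}[Covering lemma]\label{lem:cover}
Let $1/n\ll\xi,1/h$ and $0\le b\le h$. Let $G_0$ and $R$ be as in Lemma~\ref{lem:div}, with $\delta(G_0)\ge0.95n$. Then there is $R^*\subseteq R$ with $\Delta(R^*)\le\sqrt n$ such that $G':=G_0\cup R^*$ decomposes into copies of $H_b$, and each $v\in V$ plays the role of each vertex of $H_b$ in exactly $d_{G'}(v)/(6h^3)$ of these copies.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_s$ be the vertices of $H_b$, and let $c$ be a proper colouring of $H_b$ by $\bZ_3$. Place $u_i$ at the element $(c(u_i),e_i)$ of $\bZ_3\times\bZ_3^s$, where $e_i$ is the $i$th unit vector. The differences $e_i-e_j$ with $i\ne j$ are all distinct, so the translates of $H_b$ are edge-disjoint. Their union $F$ is $6h^3$-regular and has chromatic number three. Each vertex of $F$ plays each role in exactly one translate.

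Apply Lemma~\ref{lem:div} with $K:=6h^3|V(F)|$. The resulting graph $G'$ is $F$-divisible, so Theorem~\ref{thm:dec} decomposes it into copies of $F$. Each $v$ lies in $d_{G'}(v)/(6h^3)$ of them. Split every copy of $F$ into its translates of $H_b$.
\end{proof}

\section{Absorbers}\label{sec:absorbers}

\begin{defin}[Absorber]
An \emph{absorber} is a labelled triangulation $T$ with a family of vertex-disjoint triangulated discs, called \emph{cells}, and a system of ports for $V(T)$ which lie outside the cells. A cell has no interior vertices, and its vertices have distinct labels. The triangular cells are of two kinds.
\begin{itemize}
\item An \emph{optional vertex} is a triangular cell together with a fourth label. To \emph{insert} it is to subdivide the cell by a vertex with this label.
\item An \emph{optional tube} is a pair of triangular cells with six distinct labels, together with a specified tube between them. To \emph{insert} it is to add this tube.
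\end{itemize}
No cell belongs to two options. Any other cell may be \emph{retriangulated} by changing its diagonals.
\end{defin}

\begin{lemma}[Absorbing lemma]\label{lem:absorb}
There is an absolute constant $C_0$ for which the following holds. Let $1/n\ll p\ll\beta\ll1/C_0$, and let $G$ and $R$ be as in Lemma~\ref{lem:reserve}. Put $N:=2\lceil pn^2\rceil$. Let $0\le w\le9N$ be an integer, and let $S_0$ be a surface of Euler genus at most two.

Then there are a graph $A$ with $R\subseteq A\subseteq G$ and an absorber $T$ on $S_0$, with $N$ optional vertices and $N$ optional tubes, such that the following hold.
\begin{enumerate}[label={\rm(A\arabic*)}]
\item\label{A1} We have $|T|=|A|-w$, and all edges of $T$ cover pairs in $A$.
\item\label{A2} Let $U\subseteq R$, and insert any $k$ optional vertices and any $j$ optional tubes, where $|U|+3k+6j=w$. Then the other cells can be retriangulated so that each pair in $A-U$ is covered exactly once and no other pair is covered.
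\item\label{A3} We have $\Delta(A)\le C_0pn$, and each label occurs on at most $C_0pn$ faces of $T$.
\item\label{A4} Each label belongs to $(2\pm0.1)pn$ optional vertices. For all $u,v\in V$, we have $|d_A(u)-d_A(v)|\le pn/10$ and $|n_T(u)-n_T(v)|\le pn/10$.
\end{enumerate}
\end{lemma}

We first build the absorber with abstract \emph{symbols} in place of labels. Several vertices may carry the same symbol, and an edge covers the pair of symbols at its ends. Labels are assigned to the symbols in the last step.

\subsection{Templates}
Montgomery~\cite{Mont} proved the following for all large $z$. There is a bipartite graph of maximum degree at most $100$, with classes $X$ and $Y\cup Z$, where $|X|=3z$ and $|Y|=|Z|=2z$, which contains a perfect matching between $X$ and $Y\cup Z'$ for every $Z'\subseteq Z$ of size $z$. Moving $w$ vertices from $Z$ to $Y$ and deleting $z-w$ others from $Z$ gives the form we need.

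\begin{lemma}\label{lem:template}
Let $z$ be large and $0\le w\le z$. There is a bipartite graph of maximum degree at most $100$, with classes $X$ and $Y\cup Z$, where $|X|=3z$, $|Y|=2z+w$ and $|Z|=z$, such that deleting any $w$ vertices of $Z$ leaves a graph with a perfect matching.
\end{lemma}

\subsection{Transformers and selectors}
Let $d$ and $e$ be disjoint pairs of symbols. A \emph{transformer} from $d$ to $e$ uses a pair $d^*$ of two new symbols, and consists of two quadrilateral cells. The first has diagonals $d$ and $d^*$, and the second has diagonals $d^*$ and $e$. The transformer is \emph{idle} if we draw $d$ in the first cell and $d^*$ in the second. It is \emph{active} if we draw $d^*$ in the first and $e$ in the second. Each of its eight sides has exactly one end in $d^*$, and they cover eight distinct pairs.

Now let $e_1,\dots,e_{100}$ be pairs of symbols, not necessarily distinct. A \emph{selector} for this list is built as follows. Take a $200$-gonal cell with new symbols $c_0,\dots,c_{199}$ in cyclic order. For $1\le i\le100$, let $\tau_i$ be the set of diagonals $c_ac_b$ with $a+b\equiv2i$ or $2i+1\pmod{200}$. Each $\tau_i$ is a zigzag of $197$ diagonals which triangulates the polygon, and the $\tau_i$ partition the set of all diagonals. (This is Walecki's construction.) Take a matching $M$ of $196$ pairs of new symbols. For each $i$, choose a bijection $t\colon\tau_i\to M\cup\{e_i\}$. For every diagonal $d$, add a transformer from $d$ to $t(d)$.

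The \emph{internal pairs} of the selector are all the diagonals $d$, all the pairs $d^*$, and the pairs in $M$. In \emph{state $i$}, we triangulate the $200$-gon by $\tau_i$, make the transformers of the diagonals in $\tau_i$ active, and leave the others idle. The next fact is immediate from the construction.

\begin{fact}\label{fact:selector}
In state $i$, the diagonals drawn in the cells of a selector cover $e_i$ and every internal pair exactly once, and cover nothing else.
\end{fact}

\subsection{Proof of the Absorbing lemma}\mbox{}

\smallskip\noindent\emph{Step 1: The cells.}
Let $z:=|R|+9N$, and take the graph given by Lemma~\ref{lem:template}. We identify $Y\cup Z$ with the edge set of a graph on symbols, made up of the following vertex-disjoint parts. The set $Y$ is a matching. The set $Z$ consists of a matching $Z_R$ of size $|R|$, of $N$ stars with three edges, and of $N$ cycles of length six.

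For each star, create a triangular cell on its leaves. With the centre of the star, this will be an optional vertex. For each $6$-cycle, create two triangular cells, one on each of its colour classes. With the edges of the cycle, these will be an optional tube. For each $x\in X$, list the neighbours of $x$ in the template as $e_1,\dots,e_{100}$, repeating some if necessary, and create a selector for this list. Put every selector into state $1$.

There are $O(z)$ cells, and each symbol occurs on $O(1)$ of them. Here and in Step~2, all implied constants are absolute.

\smallskip\noindent\emph{Step 2: The surface.}
Start with a fixed simplicial triangulation of $S_0$ and repeatedly divide every triangle into four. This gives a triangulation of bounded degree with $O(z)$ vertices in which we can choose vertex-disjoint faces, one for each cell. Draw each cell inside its face. If $S_0$ is orientable, reflect triangular cells where necessary so that the optional tubes respect the orientation.

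Triangulate the annulus around each cell as follows. Divide the boundary of the cell into three paths, each with at least one edge, and join each corner of the surrounding face to all vertices of one path. Then subdivide every face which lies outside the cells, and give each vertex not on a cell its own new symbol. Call the result $T$. Every vertex lies on at least three faces outside the cells, so Fact~\ref{fact:ports} provides the ports.

Call an edge of $T$ \emph{fixed} if it is not a diagonal of a cell. Let $J$ be the graph on the symbols whose edges are
\begin{equation}\label{eq:J}
\text{the pairs covered by fixed edges, the internal pairs of all selectors, and $Y\cup Z$.}
\end{equation}
No pair arises twice in \eqref{eq:J}. Indeed, a vertex outside the cells has its own symbol and has neighbours on at most one cell, so its edges cover distinct pairs which occur nowhere else. The sides of a transformer are the only other edges of $J$ with exactly one end in its pair $d^*$. The sides of the $200$-gons and of the triangular cells are clearly distinct from each other and from the remaining pairs.

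There is an absolute constant $C$ such that $|V(J)|\le Cpn^2$, both $J$ and $T$ have maximum degree at most $C$, and each symbol is carried by at most $C$ vertices of $T$.

Call the ends of the edges in $Z_R$ \emph{roots}. A non-root symbol adjacent to a root either lies in a pair $d^*$ or belongs to a vertex outside the cells. In both cases, all its root neighbours lie in one edge of $Z_R$. Hence two roots within distance two in $J$ form an edge of $Z_R$.

\smallskip\noindent\emph{Step 3: The labels.}
The \emph{type} of a symbol records its degree in $J$, the number of vertices of $T$ which carry it, and whether it is the centre of a star. There are at most $D:=2(C+1)^2$ types.

Choose a uniformly random bijection from $Z_R$ to $R$. Label the two ends of each edge of $Z_R$ by the ends of its image, in a random order. By Step~2, this partial labelling of $J$ is $G$-good, and the load of $v$ is $d_R(v)\le pn$. Let $W$ be the set of roots of some type. The roots labelled $v$ are obtained by sampling $d_R(v)$ edges of $Z_R$ without replacement and taking a random end of each. So by Hoeffding's inequality~\cite{Hoeffding} and \ref{R1}, with high probability every label $v$ is used on
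\[
d_R(v)\frac{|W|}{2|R|}\pm n^{2/3}=\frac{|W|}{n}\pm4n^{2/3}
\]
elements of $W$, for every type. Fix such an outcome.

Apply Lemma~\ref{lem:balanced} with $\eta:=Cp$, partitioning the remaining symbols by type. This gives a $G$-good labelling of $J$. Let $A$ be the image of $J$, so $R\subseteq A\subseteq G$ and $|A|=|J|$. Give each vertex of $T$ the label of its symbol. The symbols on a cell, or in a single option, are pairwise within distance two in $J$. So they receive distinct labels, and $T$ is an absorber.

\smallskip\noindent\emph{Step 4: Verification.}
All loads are at most $3Cpn$, which gives \ref{A3} for a suitable $C_0$. If there are $s$ symbols of some type, then each label is used on $s/n\pm2C\sqrt\beta pn$ of them. Summing over the types gives \ref{A4}, since $\beta\ll1/C_0$. By Fact~\ref{fact:selector} and \eqref{eq:J}, we have $|T|=|J|-|Y|-|Z|+|X|=|A|-w$, and \ref{A1} follows.

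For \ref{A2}, delete from $Z$ the edges of $Z_R$ which correspond to $U$, and the edges of the stars and cycles whose options were inserted. These are $|U|+3k+6j=w$ elements. What remains of the template has a perfect matching. Put the selector of each $x\in X$ into a state in which it covers the partner of $x$. Now the selectors cover their internal pairs and all remaining elements of $Y\cup Z$, each exactly once. The inserted options cover their own stars and cycles, and the fixed edges are unchanged. Thus exactly the pairs in $A-U$ are covered, each of them once. \qed

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose first that the map exists. Put a vertex in each country, and for each pair of empires draw one edge across a common border. This gives a simple graph on $S$ with $\binom n2$ edges and at most $\sum m_v$ vertices. So \eqref{eq:euler} follows from Euler's formula.

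For the converse, choose constants with $h$ even, $1/\beta\in\bN$ and
\[
1/n_0\ll1/h\ll\eps\ll p_2\ll p_1\ll\beta\ll1/C_0 .
\]
Repeatedly decrease a largest $m_v$ by one, as long as it stays positive and \eqref{eq:euler} remains true. The sizes still differ by at most $\eps n$. If they all become $1$, we are done by Theorem~\ref{thm:RY}. So we may assume that
\[
r:=3(M-\chi(S))-\binom n2\in\{0,1,2\},\qquad\text{where } M:=\sum_{v\in V}m_v .
\]

\smallskip\noindent\emph{Step 1: Setting aside the absorber.}
We say that we are in Case~1 if $m_v\le p_1n$ for all $v$, and in Case~2 otherwise. In Case~$i$, put $p:=p_i$ and $N:=2\lceil pn^2\rceil$. Let
\[
w:=3(M-n)+3N\ \text{ in Case 1},\qquad w:=3N/2\ \text{ in Case 2}.
\]
In both cases $0\le w\le9N$. If $S$ is orientable, let $S_0$ be the sphere. Otherwise let $S_0$ be the projective plane or the Klein bottle, whichever satisfies $\chi(S_0)\equiv\chi(S)\pmod2$.

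Take $G,B,R,\cF_1,\cF_2$ from Lemma~\ref{lem:reserve}, and take $A$ and $T$ from Lemma~\ref{lem:absorb}. Let $Q$ consist of any $r$ edges of $A-R$. These are the pairs which will be covered twice.

We will construct a connected labelled triangulation $T'$ from $T$ by adding orientable components, adding tubes and merging vertices. No face inside a cell will be removed. For some $U\subseteq R$ with $|U|\le\eps n^2$, we will ensure that
\begin{equation}\label{eq:goal}
\text{the new edges cover each pair in $(K_n-A)\cup Q\cup U$ once, and no other pair.}
\end{equation}

Let us first see how to finish from here. Define
\[
k_v:=m_v-n_{T'}(v),\qquad k:=\sum_{v\in V}k_v,\qquad j:=\frac{\chi(T')-\chi(S)}2 .
\]
Note that $j$ is an integer, since $\chi(T')\equiv\chi(S_0)\pmod 2$. By \ref{A1} and \eqref{eq:goal}, we have $|T'|=\binom n2+r-w+|U|$. By \eqref{eq:count}, we have $|T'|=3(M-k-\chi(S)-2j)$. Comparing these gives
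\begin{equation}\label{eq:budget}
|U|+3k+6j=w .
\end{equation}
This identity does not depend on the signs of $j$ and the $k_v$. We will use it to check that
\begin{equation}\label{eq:range}
0\le j\le N\qquad\text{and}\qquad0\le k_v\le1.9pn\ \text{ for all }v\in V .
\end{equation}

Given \eqref{eq:range}, we insert $j$ optional tubes, and $k_v$ optional vertices with label $v$ for each $v$. This is possible by \ref{A4}. By \eqref{eq:budget} and \ref{A2}, we can then retriangulate the other cells so that the edges of the absorber cover exactly $A-U$. Together with \eqref{eq:goal}, this means that every pair is covered. Each label $v$ is used exactly $m_v$ times. The resulting surface is connected, has Euler characteristic $\chi(S)$, and is orientable if and only if $S_0$ is. So it is homeomorphic to $S$, and the dual map is as required.

It remains to construct $T'$ and to verify \eqref{eq:range}.

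\smallskip\noindent\emph{Step 2: Small empires (Case 1).}
Add the base $B$ to $T$. By \ref{R3} and \ref{A3}, the pair $(\cF_1,G-A)$ is $\beta/4$-rich. Apply Lemma~\ref{lem:merge} with $\eta:=C_0p$ to merge every vertex of $T$ into $B$. The new edges cover a graph $U_1\subseteq G-A$ with $\Delta(U_1)\le4\sqrt{C_0p}\,n$.

Let $G_0:=(G-A-U_1)\cup Q$. This graph is edge-disjoint from $R$ and has minimum degree at least $0.95n$. By \ref{R2}, we can apply Lemma~\ref{lem:cover} with $b:=h$. This gives $R^*\subseteq R$ and a decomposition of $G_0\cup R^*$ into dense pieces. Add each of these as a new labelled component, with its system of ports. Since $H_h$ has $3h^2$ vertices, each label occurs on at most $4\cdot3h^2\cdot n/(6h^3)=2n/h$ of these ports. Their edges cover pairs in $G$.

No face of $\cF_2$ has been removed, and $(\cF_2,R-R^*)$ is $\beta p^4/6$-rich. Apply Lemma~\ref{lem:merge} with $\eta:=2/h$ to merge all vertices of the pieces into $B$. The new edges cover a graph $U_2\subseteq R-R^*$. Let $T'$ be the result, and put $U:=R^*\cup U_2$. Then $|U|\le\eps n^2$, and \eqref{eq:goal} holds because $B$ covers $K_n-G$.

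Each label occurs exactly once in $T'$, and $T'$ covers the connected graph $G_0$. So $T'$ is connected. Moreover, $k_v=m_v-1\in[0,pn]$ and $k=M-n$. Now \eqref{eq:budget} gives $6j=3N-|U|$, and \eqref{eq:range} follows.

\smallskip\noindent\emph{Step 3: Large empires (Case 2).}
Here we do not use the base. Let $G_0:=(K_n-A)\cup Q$, which is edge-disjoint from $R$ and has minimum degree at least $0.95n$. Let $g:=2-\chi(S)$. Since $M\ge p_1n^2/2$ and $|A|\le C_0p_2n^2$, we have
\[
3g=\binom n2+r+6-3M\le|G_0| .
\]
So $b:=\lfloor3gh/|G_0|\rfloor$ satisfies $0\le b\le h$. Apply Lemma~\ref{lem:cover} with this $b$ to obtain $R^*$ and a decomposition of $G':=G_0\cup R^*$. Add each piece as a new labelled component. There are $s:=|G'|/(3h^2)\le n^2/h^2$ pieces, and the sum of their Euler genera is
\[
g':=\frac{|G'|}{3h^3}\,b\,(h-1)(h-2).
\]
As $|G_0|\le|G'|\le|G_0|+n^{3/2}$, the choice of $b$ gives
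\begin{equation}\label{eq:genus}
g-n^2/h\le g'\le(1-1/h)g .
\end{equation}

We now connect the components. Arrange $T$ and the pieces in a row, with $T$ first. Fix one port of $T$, and two vertex-disjoint faces in each piece, chosen in the same way in all copies of $H_b$. Between any two consecutive components, place a new octahedron. Join two opposite faces of it by tubes to one of the chosen faces on either side, using each chosen face at most once.

Let $J'$ be the graph formed by the $24s$ edges just added, so $\Delta(J')\le6$. The $6s\le n^2/h$ vertices of the octahedra are still unlabelled. The labelled vertices are independent in $J'$, and two of them at distance two lie on the same chosen face. So this partial labelling of $J'$ is $(R-R^*)$-good. Its loads are at most $6h\cdot n/(6h^3)+1\le n/h$. By \ref{R2}, we can apply Lemma~\ref{lem:label} to $J'$ and $R-R^*$, with $\eta=\eta':=1/h$ and $\xi:=p^6/3$. This labels the octahedra, using each label at most $\eps n$ times, so that $J'$ covers a graph $U_2\subseteq R-R^*$.

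Let $T'$ be the result, and put $U:=R^*\cup U_2$. Then $T'$ is connected, $|U|\le\eps n^2$, and \eqref{eq:goal} holds.

The surface of $T'$ is the connected sum of $S_0$ and the pieces. Hence $2j=g-g'-g_0$, where $g_0$ is the Euler genus of $S_0$. If $S$ is orientable, then $g_0=0$, and $j\ge0$ by \eqref{eq:genus}. Otherwise $g>0$, so $g-g'$ is a positive integer by \eqref{eq:genus}. It has the same parity as $g_0\in\{1,2\}$, and again $j\ge0$. In both cases $j\le n^2/h\le N$.

Finally, let $\lambda:=|V(H_b)|/(6h^3)\le1$. For all $v\in V$, we have
\[
n_{T'}(v)=n_T(v)+\lambda\,d_{G'}(v)\pm\eps n
\qquad\text{and}\qquad
d_{G'}(v)=n-d_A(v)\pm2\sqrt n .
\]
By \ref{A4} and the assumption on the $m_v$, any two of the numbers $k_v$ therefore differ by at most $pn/5+4\eps n\le pn/4$. By \eqref{eq:budget}, their average is
\[
\frac kn=\frac{N}{2n}-\frac{|U|+6j}{3n}=pn\pm\frac{pn}4 .
\]
So $pn/2\le k_v\le3pn/2$ for all $v$. This proves \eqref{eq:range} and completes the proof. \qed

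\subsection{Proofs of Theorem~\ref{thm:empire} and Corollary~\ref{cor:split}}

\begin{proof}[Proof of Theorem~\ref{thm:empire}]
Let $n_0\ge 8$ be as in Theorem~\ref{thm:main}, and suppose that $n:=H(S,m)\ge n_0$. The number $n$ lies between the roots of $x^2-(6m+1)x+6\chi(S)$, which means that $\binom n2\le3(mn-\chi(S))$. Theorem~\ref{thm:main}, with all $m_v$ equal to $m$, gives a map on $S$ with $n$ pairwise adjacent empires. So $c(S,m)\ge n$, and equality follows from \eqref{eq:heawood}.

The inequality $H(S,m)<n_0$ bounds both $m$ and the Euler genus of $S$. So it holds for only finitely many pairs $(S,m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
After $\ell$ splittings, $K_n$ becomes a simple graph with $n+\ell$ vertices and $\binom n2$ edges. So the lower bound follows from Euler's formula. Conversely, let $\ell$ be the stated number. Apply Theorem~\ref{thm:main} with sizes $m_v$ which sum to $n+\ell$ and differ by at most one. Put a vertex in each country and draw one edge for each pair of empires. This graph embeds in $S$ and arises from $K_n$ by at most $\ell$ splittings.
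\end{proof}

\section{Achieving divisibility}\label{sec:div}

We finish with the proof of Lemma~\ref{lem:div}. It uses a simple graph version of the degree shifters of~\cite{GKLO}.

Let $u,v\in V$, possibly equal. A \emph{$(u,v)$-shifter} is obtained from a copy of $K_{K,K}$ which avoids $u$ and $v$ by deleting an edge $ab$ and adding the edges $ua$ and $vb$. Adding a shifter to a graph raises the degrees of $u$ and $v$ by one each (or that of $u$ by two, if $u=v$). All other degrees are unchanged modulo $K$.

\begin{proof}[Proof of Lemma~\ref{lem:div}]
Form a list in which each $v\in V$ occurs $q(v)$ times, where $0\le q(v)<K$ and $q(v)\equiv-d_{G_0}(v)\pmod K$. Since $K$ and the degree sum of $G_0$ are even, the list has even length. Split it into pairs. It suffices to find edge-disjoint shifters in $R$, one for each pair, whose union has maximum degree at most $\sqrt n$.

We choose the shifters one at a time. Call a vertex \emph{heavy} if it lies in at least $n^{1/3}$ chosen edges. We never put a heavy vertex into a copy of $K_{K,K}$, so every vertex lies in at most $n^{1/3}+2K\le\sqrt n$ chosen edges. Only $O(n)$ edges are chosen in total, and so only $O(n^{2/3})$ vertices become heavy.

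Let $(u,v)$ be the next pair. By assumption, there are at least $\xi^2n^2$ ordered pairs $(a,b)$ with $ua,ab,bv\in R$. Discard those for which one of these three edges has already been chosen, and those for which $a$ or $b$ is heavy or lies in $\{u,v\}$. At least $\xi^2n^2/2$ pairs remain. By the theorem of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST}, they include all pairs in $X\times Y$ for some sets $X,Y$ of size $K$. These sets are disjoint because $R$ has no loops. They give the required $(u,v)$-shifter.
\end{proof}

\end{document}
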